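\documentclass[12pt]{article}
\usepackage[letterpaper,margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
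\newcommand{\CE}{\mathcal{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\SD}{\mathscr{D}}

\begin{document}
\title{Unimodular Invariant Bilinear Forms and Rationality\\ of Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we relate the representation theory of a vertex operator algebra $V$ of CFT type to the reduction of its invariant bilinear form modulo primes. We say that $V$ has good reduction at $p$ if it has a $C_2$-cofinite $p$-integral form on which the invariant bilinear form is unimodular. We first show that divided powers of $L_{-1},L_0,L_1$ then act integrally on all modules, and we next prove a Liouville theorem for four-point functions by Frobenius descent over a finite field. Our main theorem states that good reduction at a single prime $p$ forces $V$ to be rational, forces every irreducible module other than $V$ to have positive conformal weight, and forces the global dimension to be prime to $p$. It follows that a vertex operator algebra with good reduction at every prime is holomorphic.
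\end{abstract}

\section{Introduction}

A vertex operator algebra of CFT type which is isomorphic to its contragredient module carries a unique invariant bilinear form with $(\1,\1)=1$ (see \cite{FHL}, \cite{L}). Li and Mu \cite{LM} developed the corresponding theory in characteristic $p$, where $\mathfrak{sl}_2$ has to be replaced with its algebra of divided powers $\CH$. For the vertex algebras of CFT type in their theory which carry a nonzero invariant form, the radical of that form is the maximal proper graded ideal. Thus the determinants of the invariant form decide whether a vertex operator algebra stays simple modulo $p$.

These determinants have been studied in important examples. The standard integral form of a lattice vertex operator algebra $V_L$ is unimodular when $L$ is (see \cite{B1}, \cite{DG1,DG2}), and Carnahan \cite{C} constructed a unimodular integral form of the moonshine module. In both cases the vertex operator algebra is holomorphic, that is, rational with only one irreducible module. For a lattice, the determinant is the order of $L^*/L$, which is the number of irreducible $V_L$-modules. A general vertex operator algebra has no dual lattice from which its modules could be read off, and one would like to know what the determinants say about modules.

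We show here that they say a great deal, even at one prime. Let $R\subset\BC$ be a discrete valuation ring with finite residue field of characteristic $p$. We say that $V$ has \emph{good reduction at $p$} if, for some such $R$, it has an $R$-form $U$ on which the invariant form is unimodular and for which $U/C_2(U)$ is a finitely generated $R$-module. The prime is arbitrary, $R$ may be ramified, and the conformal vector need not belong to $U$. The main result (Theorem \ref{main}) is the following.

\begin{quote}
\emph{If $V$ has good reduction at one prime $p$, then $V$ is rational, the conformal weight of every irreducible module other than $V$ is a positive rational number with denominator prime to $p$, and the global dimension of the category of $V$-modules is prime to $p$.}
\end{quote}

Accordingly, logarithmic vertex operator algebras and non-unitary minimal models have bad reduction at every prime. Positivity of conformal weights is usually a consequence of unitarity, whereas here it comes from a $p$-adic condition. By using all primes we obtain the general form of what is observed for unimodular lattices and for the moonshine module (Theorem \ref{global}).

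\begin{quote}
\emph{If $V$ has good reduction at every prime, in particular if it has a $C_2$-cofinite unimodular $\BZ$-form, then $V$ is holomorphic.}
\end{quote}

Let us describe the three steps of the proof. The first is an integrality theorem for modules. If $P$ is a high power of $p$, the coordinate change $z\mapsto z+tz^{P+1}$ acts integrally on a finite set of generating fields, hence on $U$. By unimodularity, its adjoint sends the vacuum to an element $\bu$ of $U[[t]]$. The vertex operator of $\bu$ on any module has a triangular factorization, and the middle factor is $(1+s)^{L_0}$ for a parameter $s$ of $R[[t]]$. We deduce that every $U$-submodule of an $\BN$-graded $V$-module is stable under the divided powers that generate $\CH$. In particular, $L_0$ is diagonalizable with $p$-integral eigenvalues.

The second step concerns four-point functions of vectors of the least conformal weight. After a normalization, they are multivalued holomorphic functions on a compact Riemann surface. Such functions need not be constant in general. But the first step bounds their divided derivatives $p$-adically, and we show that this forces them to be constant. Consequently there are no negative weights, and taking the weight-zero subspace is a lax monoidal functor. In the third step we represent the dual of this functor by a commutative algebra $A$, which is a projective object. Its existence implies that the module category is semisimple, and a further argument shows that $A=V$.

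We use McRae's recent theorem \cite{M3} that the module category of a simple self-dual $C_2$-cofinite vertex operator algebra is modular, although possibly not semisimple. Several other ideas are borrowed. An integral form of the enveloping algebra of the Virasoro algebra was shown to act in the case of unimodular lattices by Borcherds \cite{B2}. Lemma \ref{finite} is a variant of the spanning set results of \cite{Bu} and \cite{Gr2}, and Lemma \ref{ward} is an integral version of Huang's derivation of differential equations \cite{H2}. The periodicity argument in Lemma \ref{stratified} is that of Lange and Stuhler \cite{LS}, as used by Esnault and Mehta \cite{EM}.

Earlier work on rationality and reduction has mostly gone from characteristic zero to characteristic $p$, for particular families such as $L(\frac12,0)$ in \cite{DR} and framed algebras in \cite{DLR}. Integral forms of affine and lattice algebras were studied in \cite{M1}, and Zhu algebras and conformal blocks over general bases in \cite{Gr1,Gr2}. In characteristic zero, McRae \cite{M2} derived rationality from semisimplicity of the Zhu algebra. Our conclusions concern $V$. We do not prove that the reduction of $U$ is itself rational, and we do not prove a general converse.

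Section 2 contains definitions and the known results that we need. The three steps are carried out in Sections 3, 4 and 5. In Section 6 we treat lattice and Virasoro vertex operator algebras, and we show that the cofiniteness of $U$ cannot be omitted.

\section{Basics}

Throughout, $V=\bigoplus_{n\in\BN}V_n$ is a vertex operator algebra over $\BC$ with $V_0=\BC\1$ and with a nondegenerate invariant bilinear form, normalized by $(\1,\1)=1$. Then $V$ is simple and self-dual. To avoid trivialities we assume $V\neq\BC\1$, so that $V_n\ne0$ for all large $n$. We write
\[
Y(v,x)=\sum_{n\in\BZ}v_{(n)}x^{-n-1},\qquad Y(\omega,x)=\sum_{n\in\BZ}L_nx^{-n-2},\qquad L_{\pm1}^{(k)}=L_{\pm1}^k/k!.
\]
The form is symmetric, and $L_{-n}$ is adjoint to $L_n$. The letter $R$ denotes a discrete valuation ring contained in $\BC$, with fraction field $K$, uniformizer $\pi$, and finite residue field $\BF$ of characteristic $p$. The case $p=2$ is allowed.

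\begin{definition}
An \emph{$R$-form} of $V$ is an $R$-submodule $U=\bigoplus_{n}U_n$ such that $U_n$ is the $R$-span of a basis of $V_n$, $\1\in U$, $\omega\in KU$, and $u_{(n)}v\in U$ for $u,v\in U$, $n\in\BZ$. It is \emph{unimodular} if
\[
U=\{v\in V\mid (v,U)\subset R\}.
\]
It is \emph{$C_2$-cofinite} if $U/C_2(U)$ is a finitely generated $R$-module, where $C_2(U)$ is the $R$-span of the vectors $u_{(-n)}v$ with $u,v\in U$, $n\ge2$. A unimodular $C_2$-cofinite form is called \emph{good}. We say that $V$ has \emph{good reduction at $p$} if it has a good $R$-form for some $R$ of residue characteristic $p$.
\end{definition}

For any $R$-form we have $U_0=R\1$. If $U$ is $C_2$-cofinite, then so is $V$, and there is an integer $d$ with $U_n\subset C_2(U)$ for $n>d$. Induction on the weight shows that $U_{\le d}=\bigoplus_{n\le d}U_n$ then generates $U$ as a vertex algebra over $R$.

\begin{remark}\label{H-form}
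Every $R$-form is stable under $L_{-1}^{(k)}$, as $L_{-1}^{(k)}u=u_{(-k-1)}\1$. Taking adjoints, a unimodular form is stable under $L_1^{(k)}$. Conversely, suppose that $U$ is stable under all $L_1^{(k)}$. Then the invariant form is $R$-valued on $U$, and $U/\pi U$ is an $\CH$-module vertex algebra in the sense of \cite{LM}. The radical of its invariant form is the maximal proper graded submodule. So such a form $U$ is unimodular exactly when $U/\pi U$ is a simple graded module over itself.
\end{remark}

By an $\BN$-graded module we mean an admissible module $W=\bigoplus_{n\in\BN}W(n)$. The operator $L_0$ preserves each $W(n)$, but is not assumed to be diagonalizable. A \emph{$U$-submodule} of $W$ is an $R$-submodule which is stable under all $u_{(n)}$ with $u\in U$. We write $Uw$ for the $U$-submodule generated by $w$.

\begin{lemma}\label{finite}
Let $U$ be a $C_2$-cofinite $R$-form, let $w$ be a homogeneous vector in an $\BN$-graded $V$-module $W$, and set $M=Uw$. Then each $M(n)$ is a finitely generated $R$-module. For large $n$, $M(n)$ is spanned by vectors $u_{(-1)}m$ with $m\in M$ homogeneous and $u\in U$ homogeneous of positive weight.
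\end{lemma}

\begin{proof}
Let $G_jM$ be the $R$-span of the vectors $u^1_{(n_1)}\cdots u^l_{(n_l)}w$ with $u^i\in U$ homogeneous and $\sum\wt u^i\le j$. For $u\in U_e$, the mode $u_{(n)}$ induces an operator $\bar u_{(n)}$ on $\gr M$ which raises the filtration degree by $e$. By the commutator formula, these operators generate a commutative $R$-algebra $\Gamma$, and $\gr M=\Gamma w$. As $u_{(n)}w=0$ for large $n$, the series $\bar u(x)=\sum\bar u_{(n)}x^{-n-1}$ lies in $\Gamma((x))$. The iterate formula gives
\[
\overline{u_{(-1)}v}\,(x)=\bar u(x)\bar v(x),\qquad \overline{u_{(-n)}v}\,(x)=0\quad\text{for }n\ge2.
\]
With $d$ as above, it follows that $\bar u(x)=0$ if $\wt u>d$, and that $\bar u(x)^{d+1}=0$ if $\wt u>0$. The coefficients of a nilpotent Laurent series lie in every prime ideal, so they are nilpotent.

Thus $\Gamma$ is generated by the nilpotent elements $\bar a_{(n)}$, where $a$ runs through a homogeneous basis of $U_1\oplus\cdots\oplus U_d$ and $n$ is bounded above. Only finitely many nonzero monomials in these generators shift the grading of $W$ by a given amount. This proves the first assertion. Only finitely many nonzero monomials contain no factor $\bar a_{(j)}$ with $j<0$. By induction on the filtration degree, for large $n$ the module $M(n)$ is spanned by vectors $a_{(j)}m$ with $j<0$. Finally, $a_{(j)}=(L_{-1}^{(-j-1)}a)_{(-1)}$ for $j<0$.
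\end{proof}

When $V$ is $C_2$-cofinite, $\CC$ denotes the category of grading-restricted generalized $V$-modules. We collect the known facts about $\CC$ that will be used.

\begin{theorem}\label{known}
Assume that $V$ is $C_2$-cofinite.
\begin{enumerate}
\item[\rm(i)] {\rm(\cite{Bu}, \cite{Mi}, \cite{H3})} Every finitely generated weak module belongs to $\CC$. The objects of $\CC$ have finite length and admit $\BN$-gradings. There are finitely many irreducible modules, and their conformal weights are rational.
\item[\rm(ii)] {\rm(\cite{H3}, \cite{HLZ})} The category $\CC$ is a finite abelian category, and it is braided monoidal under the tensor product $\boxtimes$, with unit $V$. A product of intertwining operators
\begin{equation}\label{product}
\langle w_0,\CY_1(w_1,1)\CY_2(w_2,x)w_3\rangle
\end{equation}
converges for $0<|x|<1$ and continues analytically along every path in $\BC\setminus\{0,1\}$. Near $0$, each branch is again such a product. Near $1$ and near $\infty$, each branch is given by a convergent series of the respective form
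\begin{equation}\label{other}
\langle w_0,\CY_3(\CY_4(w_1,1-x)w_2,x)w_3\rangle,\qquad
\langle w_0,\CY_5(w_2,x)\CY_6(w_1,1)w_3\rangle,
\end{equation}
with the same vectors $w_i$ and with intermediate modules in $\CC$.
\item[\rm(iii)] {\rm(\cite[Theorem 1.3]{M3}, see also \cite{M2})} The category $\CC$ is rigid, with duals given by contragredient modules, and it is ribbon with twist $e^{2\pi iL_0}$. Every transparent object, that is, every object whose double braiding with all objects is the identity, is a direct sum of copies of $V$.
\end{enumerate}
\end{theorem}

The evaluation $W'\boxtimes W\to V$ comes from the intertwining operator $\CY_W^{\ev}$ obtained from $Y_W$ by the symmetries of \cite{FHL}. If $w\in W$ and $w'\in W'$ are $L_0$-eigenvectors of the lowest weight $h$ of $W$, then
\begin{equation}\label{evaluation}
(\1,\CY_W^{\ev}(w',x)w)=\lambda\langle w',w\rangle x^{-2h}
\end{equation}
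for a nonzero constant $\lambda$.

\section{Divided powers on modules}

In \cite{LM}, an action of $\CH$ on a module is part of the data. We prove in this section that, over a finitely generated unimodular form, the divided powers act on their own.

We first recall the formula for a change of coordinate. To a series
\[
\phi(z)=c_0\exp\Big(\sum_{j\ge1}c_jz^{j+1}\frac{d}{dz}\Big)z
\]
with $c_0$ invertible, one attaches the operator $\rho(\phi)=c_0^{L_0}\exp(\sum_{j\ge1}c_jL_j)$ on $V$. Setting $\phi_z(y)=\phi(z+y)-\phi(z)$, one has (see \cite{H1})
\begin{equation}\label{huang}
\rho(\phi)Y(v,z)\rho(\phi)^{-1}=Y(\rho(\phi_z)v,\phi(z))\quad\text{for }v\in V.
\end{equation}

\begin{lemma}\label{vector}
Let $U$ be a finitely generated unimodular $R$-form. There exist a power $P\ge2$ of $p$ and rational numbers $\gamma_1=1,\gamma_2,\gamma_3,\dots$ such that
\[
\bu=\exp\Big(\sum_{i\ge1}\gamma_it^iL_{-iP}\Big)\1
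\]
belongs to $U[[t]]$.
\end{lemma}

\begin{proof}
Choose $d$ so that $U_{\le d}$ generates $U$. The restriction of $\rho(y+\sum_{j\ge1}b_jy^{j+1})$ to $KU_{\le d}$ is a matrix of polynomials in $b_1,\dots,b_d$ over $K$, and its constant term is the identity. Hence there is an $m$ such that these polynomials have coefficients in $R$ when written in the variables $p^{-m}b_j$.

Let $P>d$ be a power of $p$ and let $\phi(z)=z+tz^{P+1}$. Then $\phi_z(y)=c_0(y+\sum_{j\ge 1} b_jy^{j+1})$, where
\[
c_0=1+(P+1)tz^P,\qquad b_j=c_0^{-1}\binom{P+1}{j+1}tz^{P-j}.
\]
Since $\binom{P+1}{j+1}=\frac{(P+1)P}{(j+1)j}\binom{P-1}{j-1}$, we may take $P$ so large that $p^m$ divides $\binom{P+1}{j+1}$ for $1\le j\le d$. Then $\rho(\phi_z)a\in U[z][[t]]$ for $a\in U_{\le d}$. By \eqref{huang}, each operator $\rho(\phi)a_{(n)}\rho(\phi)^{-1}$ with $a\in U_{\le d}$ preserves $U[[t]]$. As $\rho(\phi)\1=\1$, we obtain $\rho(\phi)U\subset U[[t]]$.

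By homogeneity, $\rho(\phi)=\exp(\sum_{i\ge1}\gamma_it^iL_{iP})$ with $\gamma_i\in\BQ$ and $\gamma_1=1$. For $v\in U$ we now have $(\bu,v)=(\1,\rho(\phi)v)\in R[[t]]$. Unimodularity gives $\bu\in U[[t]]$.
\end{proof}

Let $W$ be an $\BN$-graded $V$-module. We view $T=Y_W(\bu,1)$ as a block matrix with entries $T_{ij}:W(j)\to W(i)[[t]]$.

\begin{lemma}\label{gauss}
There is a series $\beta=\pm(P-1)t+\cdots\in t\BQ[[t]]$, independent of $W$, such that
\begin{equation}\label{LDU}
T=T^-e^{\beta L_0}T^+,
\end{equation}
where $T^--1$ strictly raises the degree and $T^+-1$ strictly lowers it.
\end{lemma}

\begin{proof}
For $n\ge2$, the iterate formula reads $Y_W(L_{-n}v,1)=A_nY_W(v,1)+Y_W(v,1)B_n$, where
\[
A_n=\sum_{m\le-2}\binom{-m-2}{n-2}L_m,\qquad B_n=\sum_{m\ge-1}\binom{-m-2}{n-2}L_m.
\]
Therefore $T=e^{A}e^{B}$ with $A=\sum_i\gamma_it^iA_{iP}$ and $B=\sum_i\gamma_it^iB_{iP}$. The Lie algebra $\prod_{m\ge-1}\BQ L_m$ has no central term in its bracket, and it is the direct sum of the subalgebras $\BQ L_{-1}$, $\BQ L_0$ and $\mathfrak n=\prod_{m\ge1}\BQ L_m$. Using the Campbell--Hausdorff formula one power of $t$ at a time, we can write
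\[
e^B=e^{\alpha L_{-1}}e^{\beta L_0}e^{B^+}\quad\text{with }\alpha,\beta\in t\BQ[[t]],\ B^+\in t\mathfrak n[[t]].
\]
The linear coefficient of $\beta$ is the coefficient of $L_0$ in $B_P$, namely $\binom{-2}{P-2}=\pm(P-1)$. Now set $T^-=e^Ae^{\alpha L_{-1}}$ and $T^+=e^{B^+}$.
\end{proof}

The principal result of this section is the following.

\begin{theorem}\label{divided}
Let $U$ be a finitely generated unimodular $R$-form of $V$. Every $U$-submodule $M$ of an $\BN$-graded $V$-module $W$ is stable under $\binom{L_0}{k}$, $L_{-1}^{(k)}$ and $L_1^{(k)}$ for all $k\in\BN$.
\end{theorem}

\begin{proof}
Assume first that $M$ is graded. Call a block integral if it maps $M(j)$ into $M(i)[[t]]$. All $T_{ij}$ are integral by Lemma \ref{vector}. Let $D_l$ be the restriction of $e^{\beta L_0}$ to $W(l)$. By \eqref{LDU},
\[
T_{ij}=\sum_{l\le\min(i,j)}T^-_{il}D_lT^+_{lj}.
\]
Suppose that $T^-_{il}$, $D_l$, $T^+_{lj}$ are integral for all $i,j$ and all $l<n$. The equation for $T_{nn}$ shows that $D_n$ is integral. So is its inverse, because $D_n\equiv1$ modulo $t$. The equations for $T_{in}$ and $T_{nj}$ then show that $T^-_{in}$ and $T^+_{nj}$ are integral. By induction, $e^{\beta L_0}M\subset M[[t]]$.

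Taking $M=U$, we get $e^{n\beta}\in1+tR[[t]]$ for all large $n$, so $s=e^\beta-1\in tR[[t]]$. The linear coefficient $\pm(P-1)$ of $s$ is a unit of $R$. Hence $t\in sR[[s]]$, and for every graded $M$ we have
\begin{equation}\label{binomial}
(1+s)^{L_0}M\subset M[[s]].
\end{equation}

Now let $M$ be arbitrary, and let $w=w_0+\cdots+w_r\in M$ with $w_i\in W(i)$. Grade $W^{\oplus(r+1)}$ by raising the degrees of the $i$-th summand by $r-i$. Then $(w_0,\dots,w_r)$ is homogeneous. Apply \eqref{binomial} to the $U$-submodule it generates, and then apply the summation map onto $W$. This gives $\binom{L_0}{k}w\in Uw$. So \eqref{binomial} holds for every $M$, and it also holds for the inverse series $(1+s)^{-L_0}$.

Fix $k$ and a sign, and work in the $\BN$-graded module $W[y]/(y^{k+1})$. Put $M_y=M[y]/(y^{k+1})$. By the conjugation formulas for $e^{yL_{\pm1}}$ in \cite{FHL} and Remark \ref{H-form}, $e^{yL_{\pm1}}M_y$ is a $U$-submodule. Applying \eqref{binomial} to $M$ and to this submodule, we find for $w\in M$ that
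\[
e^{(1+s)yL_{\pm1}}w=(1+s)^{\mp L_0}e^{yL_{\pm1}}(1+s)^{\pm L_0}w\in(e^{yL_{\pm1}}M_y)[[s]].
\]
Thus $e^{syL_{\pm1}}w\in M_y[[s]]$. The coefficient of $s^ky^k$ is $L_{\pm1}^{(k)}w$.
\end{proof}

\begin{corollary}\label{diagonal}
If $V$ has good reduction at $p$, then $L_0$ is diagonalizable on every module in $\CC$, and its eigenvalues lie in $\BZ_{(p)}$.
\end{corollary}

\begin{proof}
Let $U$ be a good form, $W\in\CC$, $w\in W(n)$ and $M=Uw$. By Lemma \ref{finite}, $M(n)$ is a free $R$-module of finite rank. By Theorem \ref{divided}, $L_0$ acts on it by a matrix $H$ such that $(1+s)^H$ has entries in $R[[s]]$. Extend the valuation to a finite extension of $K$ containing the eigenvalues of $H$. For an eigenvalue $h$, each $\binom hk$ is an eigenvalue of a matrix over $R$. So $(1+s)^h$ and its inverse have integral coefficients. If $H$ had a Jordan block of size at least two for $h$, then $(1+s)^h\log(1+s)$ would have bounded coefficients, and so would $\log(1+s)$. This is false. Hence $w$ is annihilated by a polynomial in $L_0$ with simple roots, all integral over $R$. The weights of $W$ are rational by Theorem \ref{known}(i), so they lie in $\BZ_{(p)}$.
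\end{proof}

\section{A Liouville theorem for four-point functions}

For a smooth curve $C$ over a base ring, $\SD_C$ denotes the sheaf of all differential operators relative to that ring. If $x$ is an \'etale coordinate, then $\SD_C$ has a local basis consisting of the Hasse derivatives $\partial_x^{(k)}$, $k\in\BN$. A section $\sigma$ of a $\SD_C$-module is \emph{horizontal} if $D\sigma=D(1)\sigma$ for all local sections $D$ of $\SD_C$.

\begin{lemma}\label{stratified}
Let $C$ be a smooth, projective, geometrically connected curve over the finite field $\BF$, and let $\CE$ be an $\CO_C$-coherent $\SD_C$-module. Then every global section of $\CE$ is horizontal.
\end{lemma}

\begin{proof}
Let $\CE_e\subset\CE$ consist of the sections $\sigma$ with $D\sigma=D(1)\sigma$ for all $D$ of order less than $p^e$, and let $f\in\CO_C$ act on $\CE_e$ as $f^{p^e}$. By Katz's theorem \cite[Theorem 1.3]{Gi}, the $\CE_e$ are vector bundles with $\CE_0=\CE$ and $\mathrm{Fr}^*\CE_{e+1}\cong\CE_e$, where $\mathrm{Fr}$ is the absolute Frobenius map.

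Since $\deg\CE=p^e\deg\CE_e$ for all $e$, each $\CE_e$ has degree zero. A subbundle of $\CE_e$ of degree $\delta$ pulls back to a subbundle of $\CE$ of degree $p^e\delta$. So the degrees of the subbundles of the $\CE_e$ are bounded above, uniformly in $e$. The $\CE_e$ therefore form a bounded family. As $\BF$ is finite, they fall into finitely many isomorphism classes.

Hence there is an $e$ such that $\CE_e\cong\CE_{e+r}$ for infinitely many $r$. Pulling back by $\mathrm{Fr}^e$ gives $\CE\cong\CE_r$ for these $r$. Then $H^0(C,\CE_r)\subset H^0(C,\CE)$ is an inclusion of finite sets of the same size. So every global section of $\CE$ lies in $\CE_r$ for arbitrarily large $r$.
\end{proof}

Let $N$ be a positive integer prime to $p$. From now on, $C$ is the projective Fermat curve with affine equation $X^N+Z^N=1$, which is smooth over $R$. The function $x=X^N$ defines a covering of the projective line, unramified outside $0,1,\infty$, with ramification index $N$ at all points over these three. Expansion at the point $(X,Z)=(0,1)$ embeds the function field $K(C)$ in $K((X))$. Let $\CO_\eta\subset K(C)$ be the local ring at the generic point $\eta$ of the special fiber. It is a discrete valuation ring with uniformizer $\pi$, the functions $X$ and $Z$ are units in it, and $x$ is an \'etale coordinate at $\eta$.

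Consider the following two conditions on a series $G\in\BC[[X]]$:
\begin{enumerate}
\item[(a)] The $\CO_\eta$-submodule of $\BC((X))$ spanned by all $\partial_x^{(k)}G$ is finitely generated.
\item[(b)] $G$ converges near $(0,1)$ and continues holomorphically along every path in the compact Riemann surface $C(\BC)$.
\end{enumerate}
The series satisfying both form a complex vector space.

\begin{proposition}\label{liouville}
A series $G\in K[[X]]$ satisfying {\rm(a)} and {\rm(b)} is constant.
\end{proposition}

\begin{proof}
By (a), $G$ satisfies a linear differential equation over $K(C)$. With (b), this shows that the branches of $G$ span a local system $\mathbb L\subset\CO^{\rm an}$ of finite rank on $C(\BC)$. The inclusion is a global section $\iota$ of $\mathbb L^*\otimes\CO^{\rm an}$, which by GAGA is an algebraic vector bundle with connection. A differential operator with coefficients in $\BC(C)$ annihilates $G$ if and only if it annihilates all branches of $G$, that is, if and only if it annihilates $\iota$. Thus the sheaf $\SD_{C_\BC}G$ is coherent over $\CO$. It is the base change of $\SD_{C_K}G$, because $\BC\otimes_KK((X))\to\BC((X))$ is injective. So $\SD_{C_K}G$ is coherent too.

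Put $\sigma=(G,1)\in K((X))^2$, and let $\CE=\SD_C\,\sigma$, a quasi-coherent sheaf on the $R$-scheme $C$. Its restriction to the generic fiber is coherent, as we have just seen. Its stalk $\CE_\eta$ is finitely generated by (a). Since $C$ is regular of dimension two, the restriction of $\CE$ to the generic fiber extends to a vector bundle $\mathcal F$ on $C$. After multiplying $\mathcal F$ by a power of $\pi$, we have $\CE_\eta\subset\mathcal F_\eta$. Then $\CE\subset\mathcal F$ at all points of codimension one, hence everywhere. Therefore $\CE$ is coherent.

Now $\CE/\pi\CE$ is a coherent $\SD$-module on the special fiber, generated by the global section $\sigma$. By Lemma \ref{stratified}, it is generated by $\sigma$ as an $\CO$-module. Nakayama's lemma gives $\CE_\eta=\CO_\eta\sigma$. In particular, $(\partial_xG,0)$ is a multiple of $(G,1)$, and so $\partial_xG=0$.
\end{proof}

For the rest of this section and in Section 5, we assume that $V$ has a good $R$-form $U$. By Corollary \ref{diagonal}, we may choose $N$ prime to $p$ so that all weights of all modules lie in $\frac1N\BZ$. Intertwining operators then contain no logarithms, and their exponents lie in $\frac1N\BZ$. Let $h\le0$ be the least conformal weight of an irreducible module.

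Fix intertwining operators $\CY_1,\CY_2$ among modules in $\CC$, and denote the series \eqref{product} by $F(w_0,w_1,w_2,w_3)\in\BC((X))$. Here $w_i$ lies in a module $W_i$, and $\CY_1$ takes values in $W_0'$.

\begin{lemma}\label{ward}
Let $w_i\in W_i$ be homogeneous and $M_i=Uw_i$. The series $F(m_0,m_1,m_2,m_3)$ with $m_i\in M_i$ span a finitely generated module over $S=R[x,x^{-1},(1-x)^{-1}]$.
\end{lemma}

\begin{proof}
Put $(z_1,z_2,z_3)=(1,x,0)$. Let $g(z)$ be a nonnegative power of $z$ or one of the functions $(z-z_i)^{-1}$. The Jacobi identities for $\CY_1$ and $\CY_2$ give, for $v\in V$,
\begin{equation}\label{wardid}
\begin{split}
&\big\langle m_0,\ \Res_z g(z)Y(v,z)\,\CY_1(m_1,1)\CY_2(m_2,x)m_3\big\rangle\\
&\qquad=\sum_{i=1}^3F\big(m_0,\dots,\Res_yg(z_i+y)Y(v,y)m_i,\dots\big),
\end{split}
\end{equation}
where $g(z)$ is expanded at $z=\infty$ and $g(z_i+y)$ at $y=0$. All of these expansions have coefficients in $S$. Moreover, for $u\in U_e$ we have
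\begin{equation}\label{transpose}
\langle u_{(n)}m,w\rangle=(-1)^e\sum_{j=0}^e\big\langle m,(L_1^{(j)}u)_{(2e-2-n-j)}w\big\rangle,
\end{equation}
and likewise with the roles of $W_0$ and $W_0'$ exchanged. Recall that $L_1^{(j)}u\in U$.

Let $m_0,\dots,m_3$ be homogeneous with total weight $\nu$, and let $u\in U_e$ with $e>0$. We claim that the series obtained by replacing one $m_i$ with $u_{(-1)}m_i$ is an $S$-linear combination of series of total weight less than $\nu+e$.

For $i\ge1$, use \eqref{wardid} with $v=u$ and $g=(z-z_i)^{-1}$. The $i$-th term on the right is the series in question. The other two involve only modes $u_{(n)}$ with $n\ge0$, which raise the weight by less than $e$. The left side involves only modes $u_{(n)}$ with $n<0$. By \eqref{transpose}, their transposes preserve $M_0$ and lower the weight.

For $i=0$, use \eqref{transpose} with $n=-1$, and then \eqref{wardid} with $v=L_1^{(j)}u$ and the polynomial $g=z^{2e-1-j}$. Only modes $v_{(n)}$ with $n\ge0$ occur on the right. This proves the claim.

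By Lemma \ref{finite} and induction, our $S$-module is spanned by series of bounded total weight. The first assertion of that lemma shows that finitely many of them suffice.
\end{proof}

\begin{theorem}\label{constant}
We have $h=0$. Furthermore, for all $\CY_1,\CY_2$ and all vectors $w_0,\dots,w_3$ of weight zero, the series \eqref{product} is constant.
\end{theorem}

\begin{proof}
Let $w_0,\dots,w_3$ have weight $h$, write $F=F(w_0,w_1,w_2,w_3)$, and set
\[
G=x^h(1-x)^hF=(XZ)^{Nh}F.
\]
An intermediate vector of weight $n$ contributes to the three series in \eqref{product} and \eqref{other} a multiple of
\[
x^{n-2h},\qquad (1-x)^{n-2h}x^{-n},\qquad x^{-n},
\]
respectively. Here $n\in\frac1N\BZ$ and $n\ge h$. So each branch of $G$ is a series in powers $x^{n-h}$ near $0$, in powers $(1-x)^{n-h}$ near $1$, and in powers $(1/x)^{n-2h}$ near $\infty$. Since $h\le0$, all these exponents lie in $\frac1N\BN$. Hence $G\in\BC[[X]]$, and $G$ satisfies (b).

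We have $\partial_x^{(k)}F=F(w_0,w_1,L_{-1}^{(k)}w_2,w_3)$, and $L_{-1}^{(k)}w_2\in Uw_2$ by Theorem \ref{divided}. By Lemma \ref{ward} and the Leibniz rule, $G$ satisfies (a).

Let $\gamma$ be an automorphism of $\BC$ over $K$. As $V$ and $\omega$ are defined over $K$, twisting scalars by $\gamma$ takes modules to modules and intertwining operators to intertwining operators, and it preserves the rational weights. So the series $G^\gamma$, obtained by applying $\gamma$ to the coefficients, arises in the same way as $G$, and it satisfies (a) and (b). All the $G^\gamma$ solve one differential equation over $K(C)$, so their complex span is finite-dimensional. The basis of this span in reduced echelon form is fixed by every $\gamma$, and hence lies in $K[[X]]$. By Proposition \ref{liouville}, this basis consists of constants. Thus $G$ is constant.

Finally, let $W$ be irreducible of conformal weight $h$, and choose lowest weight vectors $w\in W$, $w'\in W'$ with $\langle w',w\rangle=1$. Take $\CY_2=\CY_W^{\ev}$ and $\CY_1(w,z)v=e^{zL_{-1}}Y_W(v,-z)w$. By \eqref{evaluation}, $F(w',w,w',w)=\lambda x^{-2h}+\cdots$. The corresponding $G$ is constant and has leading term $\lambda x^{-h}$ with $\lambda\ne0$. Therefore $h=0$, and $G=F$ in all cases.
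\end{proof}

\section{Rationality and positivity}

We keep the assumption that $V$ has good reduction at $p$. For $W\in\CC$, let $\Omega(W)$ be the subspace of weight zero. This is an exact functor to finite-dimensional vector spaces, with $\Omega(V)=\BC\1$. Let $\CY_\boxtimes$ denote the universal intertwining operator of a tensor product, and define
\[
\mu:\Omega(W_1)\otimes\Omega(W_2)\to\Omega(W_1\boxtimes W_2)
\]
by letting $\mu(a,b)$ be the constant term of $\CY_\boxtimes(a,x)b$. By Theorem \ref{constant}, no negative power of $x$ occurs in this series. We write $W^*$ for a dual object of $W$, with structure maps $\ev_W:W^*\boxtimes W\to V$ and $\coev_W:V\to W\boxtimes W^*$.

\begin{lemma}\label{lax}
The natural maps $\mu$ are associative and unital, and the braiding takes $\mu(a,b)$ to $\mu(b,a)$. The pairing
\[
\Omega(W^*)\otimes\Omega(W)\to\BC,\qquad \langle f,a\rangle\1=\ev_W(\mu(f,a)),
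\]
is perfect.
\end{lemma}

\begin{proof}
Let $a_i\in\Omega(W_i)$, and let $w'$ be a vector of weight zero in $((W_1\boxtimes W_2)\boxtimes W_3)'$. For $\frac12<x<1$, the associativity isomorphism $\mathcal A$ satisfies
\[
\langle w',\mathcal A\,\CY_\boxtimes(a_1,1)\CY_\boxtimes(a_2,x)a_3\rangle
=\langle w',\CY_\boxtimes(\CY_\boxtimes(a_1,1-x)a_2,x)a_3\rangle.
\]
This function is constant by Theorem \ref{constant}. Letting $x\to0$ on the left and $x\to1$ on the right, we get $\mathcal A\,\mu(a_1,\mu(a_2,a_3))=\mu(\mu(a_1,a_2),a_3)$.

The unit isomorphisms send $\CY_\boxtimes(\1,x)a$ to $a$ and $\CY_\boxtimes(a,x)\1$ to $e^{xL_{-1}}a$. The braiding sends $\CY_\boxtimes(a,x)b$ to $e^{xL_{-1}}\CY_\boxtimes(b,e^{\pi i}x)a$. Taking constant terms gives the next two assertions. The last follows from \eqref{evaluation}.
\end{proof}

Since $\CC$ is finite and $\Omega$ is exact, there is an injective object $A$ with natural isomorphisms
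\begin{equation}\label{represent}
\Hom(W,A)\cong\Omega(W)^*\cong\Omega(W^*).
\end{equation}
We treat these as identifications. Injective objects of a finite tensor category are projective (see \cite[Section 6.1]{EGNO}), so $A$ is projective. Also, $\Hom(V,A)$ is spanned by the morphism $\iota$ corresponding to $\1$.

\begin{lemma}\label{algebra}
The object $A$ is a simple commutative algebra in $\CC$ with unit $\iota$. Its multiplication $m$ satisfies
\begin{equation}\label{coev}
m\circ(f\boxtimes g)\circ\coev_W=\langle g,f\rangle\,\iota
\end{equation}
for $f\in\Hom(W,A)=\Omega(W^*)$ and $g\in\Hom(W^*,A)=\Omega(W^{**})$.
\end{lemma}

\begin{proof}
For $f\in\Omega(W_1^*)$ and $g\in\Omega(W_2^*)$, we have
\[
\mu(g,f)\in\Omega(W_2^*\boxtimes W_1^*)=\Hom(W_1\boxtimes W_2,A).
\]
This is natural in $W_1$ and $W_2$. By Yoneda's lemma there is a unique $m:A\boxtimes A\to A$ with $m\circ(f\boxtimes g)=\mu(g,f)$. By Lemma \ref{lax}, $m$ is associative and commutative with unit $\iota$. Formula \eqref{coev} holds because the dual of $\coev_W$ is $\ev_{W^*}$.

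If $f:W\to A$ is the inclusion of a nonzero ideal, we can choose $g$ with $\langle g,f\rangle=1$. By \eqref{coev}, the ideal contains the image of the unit. Hence it is all of $A$.
\end{proof}

\begin{proposition}\label{semisimple}
The category $\CC$ is semisimple.
\end{proposition}

\begin{proof}
Let $\CC_A$ be the category of right $A$-modules in $\CC$. By \cite{CST}, a simple algebra in a finite tensor category is exact. This means that $Q\boxtimes M$ is projective in $\CC_A$ whenever $Q\in\CC$ is projective and $M\in\CC_A$. By \cite{SY}, the modules over a commutative exact algebra form a rigid monoidal category under $\boxtimes_A$.

Let $M\in\CC_A$. As $A$ is commutative, it also acts on $M$ from the left, and the action $A\boxtimes M\to M$ is a map of right $A$-modules, split by $\iota\boxtimes1$. Since $A$ is projective in $\CC$, it follows that $M$ is projective in $\CC_A$. So $\CC_A$ is semisimple. Its unit $A$ is simple, and thus $\CC_A$ is a fusion category. Its Drinfeld center $\mathcal Z$ is then semisimple \cite[Theorem 9.3.2]{EGNO}.

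The braiding of $\CC$ lifts the free module functor to an exact braided tensor functor $\Phi:\CC\to\mathcal Z$. Let $\Psi$ be its right adjoint, let $B$ be the image under $\Psi$ of the unit object, and let $e$ be the counit from $\Phi(B)$ to the unit object. By rigidity, the morphism
\begin{equation}\label{projection}
B\boxtimes W\to\Psi\Phi(W)
\end{equation}
adjoint to $e\otimes1_{\Phi(W)}$ is an isomorphism. Because $\Phi$ is braided and the braiding is natural, $e\otimes1$ is unchanged by composition with the double braiding of $\Phi(B)$ and $\Phi(W)$. So \eqref{projection} is unchanged by composition with the double braiding of $B$ and $W$. Hence $B$ is transparent.

By Theorem \ref{known}(iii) and $\dim\Hom(V,B)=1$, we have $B\cong V$. Now \eqref{projection} shows that $\Phi$ is fully faithful. An exact sequence in $\CC$ splits after applying $\Phi$, and therefore it splits in $\CC$.
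\end{proof}

\begin{proposition}\label{strict}
The only irreducible module of conformal weight zero is $V$.
\end{proposition}

\begin{proof}
By \eqref{represent}, every irreducible module of conformal weight zero is a direct summand of $A$. So it suffices to prove $\dim\Omega(A)=1$.

The twist of $A$ is trivial. Hence $A$ is an $\BN$-graded vertex operator algebra containing $V$, with vertex operator $m\circ\CY_\boxtimes$ (see \cite[Theorem 3.2 and Remark 3.3]{HKL}). The space $\Omega(A)$ is a commutative algebra under $ab=a_{(-1)}b=m(\mu(a,b))$.

Let $\tau:A\to V$ be the projection with $\tau\iota=1$. As $A$ is simple, the pairing $\tau m$ is nondegenerate. We may therefore take $A^*=A$ and $\ev_A=\tau m$. Let $\kappa$ be the corresponding coevaluation. We claim that $m\kappa\ne0$. Indeed, $A$ is a Frobenius algebra, so the bimodule maps $A\to A\boxtimes A$ form a space isomorphic to $\Hom(A,V)=\BC$. This space is spanned by the comultiplication $\Delta$, for which $\Delta\iota=\kappa$. Since $\CC$ and $\CC_A$ are semisimple, $A$ is separable \cite[Proposition 2.7]{DMNO}. Thus $m\Delta$ is a nonzero multiple of the identity, and the claim follows.

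Let $\epsilon\in\Omega(A)^*$ and $\delta\in\Omega(A^*)=\Omega(A)$ correspond to $1_A$ under \eqref{represent}, so that
\[
\epsilon(a)=\langle\delta,a\rangle=\tau(\delta a).
\]
Taking $f=g=1_A$ in \eqref{coev} gives $m\kappa=\epsilon(\delta)\iota$. So $\epsilon(\delta)\ne0$. The morphism $m$ corresponds to $\mu(\delta,\delta)$, and the associativity of $\mu$ gives
\[
\epsilon(ab)=\langle\mu(\delta,\delta),\mu(a,b)\rangle=\epsilon(a)\epsilon(b).
\]
In other words, $\langle\delta a,b\rangle=\epsilon(a)\langle\delta,b\rangle$ for all $b$. As the pairing is perfect, $\delta a=\epsilon(a)\delta$. Therefore $e=\delta/\epsilon(\delta)$ is a nonzero idempotent with $ea=\epsilon(a)e$ for $a\in\Omega(A)$.

The vertex operators of elements of $\Omega(A)$ commute with each other, because $A$ has no negative weights. So $\Omega(A)$ generates a commutative associative algebra on which $L_{-1}$ is a derivation. A derivation annihilates idempotents, so $L_{-1}e=0$. By \cite{L}, $e$ is then the image of $\1$ under a $V$-module map $V\to A$. Hence $e\in\BC\1$, and so $e=\1$. We conclude that $a=\epsilon(a)\1$ for every $a\in\Omega(A)$.
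\end{proof}

Putting these results together, we arrive at the main theorem.

\begin{theorem}\label{main}
Assume that $V$ has good reduction at a prime $p$. Then:
\begin{enumerate}
\item[\rm(i)] $V$ is rational and $C_2$-cofinite.
\item[\rm(ii)] Every irreducible $V$-module not isomorphic to $V$ has positive conformal weight.
\item[\rm(iii)] All conformal weights lie in $\BZ_{(p)}$, and the global dimension $\sum_W(\dim W)^2$ of $\CC$ is an algebraic integer prime to $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{known}(i) and Proposition \ref{semisimple}, every weak module is a sum of irreducible ordinary modules. This gives (i). Assertion (ii) follows from Theorem \ref{constant} and Proposition \ref{strict}. The first part of (iii) is Corollary \ref{diagonal}, and it shows that the twist of the modular fusion category $\CC$ has order prime to $p$. By the Cauchy theorem \cite[Theorem 3.9]{BNRW}, the order of the twist and the global dimension have the same prime ideal divisors.
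\end{proof}

\begin{theorem}\label{global}
If $V$ has good reduction at every prime, then $V$ is holomorphic, and its central charge is an integer divisible by $8$. This applies in particular if $V$ has a unimodular $C_2$-cofinite form over $\BZ$, or over the ring of integers of a number field.
\end{theorem}

\begin{proof}
By Theorem \ref{main}, $V$ is rational and all conformal weights lie in $\bigcap_p\BZ_{(p)}=\BZ$. So the twist is trivial, and every module is transparent. By Theorem \ref{known}(iii), $V$ is the only irreducible module. The statement on the central charge is the usual consequence of Zhu's theorem \cite{Z}. For the last assertion, localize the given form at a prime ideal over each $p$.
\end{proof}

\section{Lattice and Virasoro vertex operator algebras}

We begin with lattices, where the obstruction in Theorem \ref{main} is the only one. Let $L$ be a positive definite even lattice with basis $\alpha_1,\dots,\alpha_r$. Set
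\[
E_\alpha(y)=\exp\Big(\sum_{n\ge1}\frac{\alpha(-n)}{n}y^n\Big)=\sum_{n\ge0}s_{\alpha,n}y^n,
\]
and let $S_L$ be the ring generated by the $s_{\alpha,n}$ for $\alpha\in L$, or equivalently by the $s_{\alpha_i,n}$. The standard $\BZ$-form of $V_L$ is $U_L=\bigoplus_{\beta\in L}S_Le^\beta$. Its dual under the invariant form is $\bigoplus_{\beta\in L}S_{L^*}e^\beta$ (see \cite{B1}, \cite{DG1}).

\begin{proposition}\label{lattice}
The form $U_L$ is $C_2$-cofinite over $\BZ$, and $V_L$ has good reduction at $p$ if and only if $p$ does not divide $\det L$.
\end{proposition}

\begin{proof}
Write $E_\alpha(x+y)E_\alpha(x)^{-1}=\sum_{n,j\ge0}s_{\alpha,n,j}y^nx^j$, so that $s_{\alpha,n,0}=s_{\alpha,n}$. The operator $Y(E_\alpha(y)\1,x)$ is this series times its annihilation part. The latter has the form $1+\sum_{i,l\ge1}Q_{il}y^ix^{-l}$, where the $Q_{il}$ preserve $U_L$. For $j\ge0$ we get
\[
(s_{\alpha,n}\1)_{(-1-j)}=s_{\alpha,n,j}+\sum_{i,l\ge1}s_{\alpha,n-i,j+l}Q_{il}.
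\]
By induction on $n$, $s_{\alpha,n,j}U_L\subset C_2(U_L)$ for $j\ge1$. The case $j=0$ then shows that $s_{\alpha,n}$ acts on the commutative ring $U_L/C_2(U_L)$ as multiplication by the class $\bar s_{\alpha,n}$ of $s_{\alpha,n}\1$.

From $Y(e^\alpha,y)e^{-\alpha}=\pm y^{-(\alpha,\alpha)}E_\alpha(y)\1$ we see that $\bar s_{\alpha,n}=0$ for $n>(\alpha,\alpha)$. As $E_\alpha E_{-\alpha}=1$, the polynomial $\sum_n\bar s_{\alpha,n}y^n$ has a polynomial inverse, so $\bar s_{\alpha,n}$ is nilpotent for $n\ge1$. Moreover, $e^\beta\in C_2(U_L)$ if $(\alpha,\beta-\alpha)\ge1$ for some $\alpha=\pm\alpha_i$, and this holds for all but finitely many $\beta$. Thus $U_L/C_2(U_L)$ is a finitely generated abelian group.

If $p\nmid\det L$, then $S_L$ and $S_{L^*}$ agree over $\BZ_{(p)}$, since $E_{\alpha/n}=E_\alpha^{1/n}$. So $\BZ_{(p)}\otimes U_L$ is a good form. The converse follows from Theorem \ref{main}(iii), as the global dimension is $\det L$.
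\end{proof}

\begin{example}
Let $L$ be a proper sublattice of finite index in the $E_8$ lattice. Then $\bigoplus_{\beta\in L}S_{E_8}e^\beta$ is a vertex subalgebra and an orthogonal direct summand of $U_{E_8}$. It is therefore a unimodular $\BZ$-form of $V_L$, although $V_L$ is not holomorphic. So in Theorems \ref{main} and \ref{global}, cofiniteness of the form cannot be replaced with cofiniteness of $V$.
\end{example}

For the standard forms of Virasoro vertex operator algebras, cofiniteness follows from unimodularity. Let $p$ be odd, let $c\in R$ have image $\bar c\in\BF$, and let $L_{\rm Vir}(\bar c,0)$ be the simple modular Virasoro vertex algebra of \cite{LM}. Denote by $L(c,0)$ the simple Virasoro vertex operator algebra over $\BC$.

\begin{corollary}
If $\dim L_{\rm Vir}(\bar c,0)_n=\dim L(c,0)_n$ for all $n$, then $c=1-\frac{6}{m(m+1)}$ for an integer $m\ge2$.
\end{corollary}

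\begin{proof}
We may assume $c\ne0$. Let $U$ be the $R$-form of $L(c,0)$ generated by $\omega$. The invariant form is $R$-valued on $U$, and the quotient of $U/\pi U$ by its radical is $L_{\rm Vir}(\bar c,0)$. So the hypothesis says that $U$ is unimodular. In characteristic $p$ we have $(\mathrm{ad}\,L_{-2})^p=0$ on the Virasoro algebra. Hence $L_{-2}^p\1$ is annihilated modulo $\pi$ by all $L_n$ with $n>0$, and it must vanish in $U/\pi U$. As $U/C_2(U)$ is spanned by the vectors $L_{-2}^j\1$, Nakayama's lemma shows that it is zero in weights at least $2p$. Thus $U$ is good.

Since $L(c,0)$ is $C_2$-cofinite, we have $c=1-6(a-b)^2/ab$ for coprime integers $a,b\ge2$, and the least conformal weight of an irreducible module is $(1-(a-b)^2)/4ab$ (see \cite{W}). By Theorem \ref{main}(ii), $|a-b|=1$.
\end{proof}

\end{document}
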